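# Polynomial relaxation for Fokker–Planck equations with nonlinear Hamiltonian drift and diffusion only at the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an anharmonic plate of side length $L$ whose interior follows Hamiltonian dynamics and whose edge is coupled to a Langevin heat bath. For the $\phi^4$ and sine-Gordon nonlinearities, among others, we prove convergence to the Gibbs measure within a time polynomial in $L$ and in the Poincaré constant of that measure. The anharmonicity is fixed as $L\to\infty$, and an arbitrary $C^1$-bounded disorder potential is allowed. For the harmonic plate with such a potential this time can be exponentially long, so an arbitrarily weak anharmonicity destroys localization. For periodic nonlinearities without disorder, the $L^2$-propagator norm decays exponentially at a rate polynomial in $1/L$. Both results follow from a regularization estimate with polynomial constants (Theorem 2.3). Its proof uses the nonlinearity to convert fast waves emitted by the heat bath into prescribed forces in the interior.

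## 1. Introduction

Let $u$ and $v$ be the displacement and velocity of a plate on the torus $\mathbb T=\mathbb R^2/L\mathbb Z^2$, with energy
$$H=\int_{\mathbb T}\Big(\tfrac12v^2+\tfrac12(\Omega u)^2+\tfrac12V(x)u^2+G(u)\Big)dx,\qquad \Omega:=1-\Delta .$$
Our subject is the kinetic Fokker–Planck (FP) equation
$$\partial_tg+\{g,H\}=\operatorname{div}_v\big(\chi(\nabla_vg+vg)\big),\tag{1.1}$$
understood as the forward equation of
$$du=v\,dt,\qquad dv=-\big(\Omega^2u+Vu+G'(u)+\chi v\big)dt+\sqrt{2\chi}\,dW.\tag{1.2}$$
Here

- $W$ is a cylindrical Wiener process on $L^2(\mathbb T)$;
- the friction $\chi(x)\ge0$ need only be present on a frame of width one around the periodic cell;
- $V\ge0$ is a disorder potential, and $G$ is the anharmonicity, for example $\lambda u^4$ or $\lambda\cos u$.

Away from the frame there may be neither noise nor dissipation. We ask how the time needed to reach equilibrium depends on $L$.

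For linear drift, Arnold, Schmeiser and Signorello [ASS] proved that the $L^2$-propagator norm of an FP-equation equals that of its drift ODE, and that the hypocoercivity index governs the short-time regularization. A normal mode localized far from the heat bath therefore makes the whole FP-equation slow. For harmonic networks, Becker and Menegaki [BM] found polynomial spectral gaps in the homogeneous case and exponentially small gaps with impurities or disorder.

For nonlinear drift, dimension-free rates are known when every velocity is thermostatted [CLW, Lu1]. With baths only at the ends, convergence of anharmonic chains of fixed length was proved in [EPR, RT], and an obstruction to a spectral gap was found in [HM2]. Villani [Vi, §9.2] raised the problem of quantitative rates. Polynomial bounds in the length were obtained by Menegaki [Me] and Lu [Lu2] for weakly anharmonic chains, by perturbing the harmonic chain. Mixing theorems for nonlinear PDEs with localized noise [LWX, CXZZ, LXZ] concern a fixed domain. On physical grounds, nonlinearity is expected to destroy localization [Ba], an effect that a perturbative argument cannot detect.

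We prove polynomial bounds for (1.2) with a fixed nonlinearity (Theorems 3.1 and 3.3). To our knowledge, they are the first non-perturbative polynomial bounds on the relaxation time of a nonlinear Hamiltonian bulk thermostatted only at its boundary. They hold in situations where the harmonic system is exponentially slow (Proposition 3.4).

The mechanism is as follows. Waves of frequency $K$ cross the plate in a time of order $L/K$, and the bath emits them constantly. We perturb the noise by a second family of such waves, correlated with the first. Through $G'''(u)$ the product of the two families exerts a non-oscillating force, whose spatial profile we can prescribe. This gives access to the slow interior modes at polynomial cost.

Several ingredients are borrowed. Gradient bounds are obtained by controlling the linearized flow, as in Bismut [Bi] and Hairer–Mattingly [HM1]. Forcing new modes through nonlinear interaction goes back to Agrachev–Sarychev [AS] and to Coron's return method [Co]. Interacting waves serve as interior sources in Kurylev–Lassas–Uhlmann [KLU]. The dyadic division of time is that of Lebeau–Robbiano [LR].

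Section 2 states the main theorem and Section 3 its applications. Section 4 sets up the control problem and treats the high modes. Section 5 constructs the interior forces. The main theorem is proved in Section 6 and the decay estimates in Section 7. Auxiliary proofs are collected in the Appendix.

## 2. Preliminaries and main result

### 2.1. Phase space and flow

Let $L\ge10$. We identify $\mathbb T$ with $Q=[-L/2,L/2]^2$ and call $\Sigma=\{x\in Q:\operatorname{dist}(x,\partial Q)\le1\}$ the *frame*. Frequencies lie in $\mathbb L=\frac{2\pi}L\mathbb Z^2$. We put $\omega_k=1+|k|^2$ and denote by $\Pi_K$ the projection onto $|k|\le K$.

Set $\|w\|_{H^r}=\|\Omega^{r/2}w\|_{L^2}$, and let $\mathcal H^r=H^r\times H^{r-2}$, with Hilbert norm $|\cdot|_r$. The energy space is $\mathcal H^2$, with inner product $\langle\cdot,\cdot\rangle$. The state space is $\mathcal X=\mathcal H^{3/4}$, with norm $|\cdot|$. The embeddings $H^2\subset L^\infty$, $L^1\subset H^{-2}$ and $H^{3/4}\subset L^4$ are uniform in $L$.

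**Definition 2.1.** *Condition A* holds with constants $B\ge2$ and $\gamma\in(0,1]$ if

1. $\chi\ge0$ is smooth, $\chi\ge1$ on $\Sigma$, $V\ge0$, and $\|\chi\|_{C^2},\|V\|_{C^1}\le B$;
2. $G\in C^3(\mathbb R)$, and $|G'(0)|$, $\|G''\|_\infty$, $\|G'''\|_\infty$, $\operatorname{Lip}(G''')$ are at most $B$;
3. $\operatorname{meas}\{s\in[a,a+1]:|G'''(s)|\le\delta\}\le B\delta^\gamma$ for all $a\in\mathbb R$, $\delta>0$.

Item (3) expresses anharmonicity. We write
$$\Lambda(a_1,\dots,a_n):=(B+L+a_1+\dots+a_n)^C,\qquad \Lambda:=(B+L)^C.$$
The constant $C$ may change from line to line. It depends only on $\gamma$ and on the order of any moment involved. The norm of $L^p(\mathbb P)$ is $\|\cdot\|_p$, and $\|Y\|_{p,r}:=\||Y|_r\|_p$.

Let $U(t)$ be the unitary group of $\ddot w+\Omega^2w=0$, and $S(t)$ the group of $\ddot w+\chi\dot w+\Omega^2w=0$. The damping is a perturbation of norm at most $CB$ on $\mathcal H^r$ for $0\le r\le2$. Since $\sum_k\omega_k^{-5/4}\le CL^2$, the Gaussian process
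$$Z_t=(z,\dot z)(t)=\int_0^tS(t-s)(0,\sqrt{2\chi}\,dW_s)$$
is continuous in $\mathcal X$. Under Condition A the nonlinearity is globally Lipschitz on $L^2$. Hence (1.2) has a unique mild solution
$$X_t=S(t)X+Z_t-\int_0^tS(t-s)\big(0,Vu+G'(u)\big)ds\tag{2.1}$$
for each $X\in\mathcal X$ (see [DZ]). Gronwall's lemma gives
$$\||X_t|\|_p\le\Lambda(|X|),\qquad t\le1/B.\tag{2.2}$$

Let $P_tf(X)=\mathbb Ef(X_t)$. We denote by $\mathcal C$ the bounded continuous functions $f$ on $\mathcal X$ that are differentiable along $\mathcal H^2$, with a bounded continuous gradient $\nabla f:\mathcal X\to\mathcal H^2$.

### 2.2. The equilibrium

Let $\mu_0$ be the Gaussian measure on $\mathcal X$ with Cameron–Martin space $\mathcal H^2$. For $G$ bounded below, the Gibbs measure is
$$d\mu\propto\exp\Big(-\int_{\mathbb T}\big(\tfrac12Vu^2+G(u)\big)dx\Big)d\mu_0 .$$
Under Condition A it is invariant, and the stationary process is reversible up to $v\mapsto-v$. Both properties hold for the Fourier–Galerkin approximations, which are finite-dimensional Langevin equations, and they pass to the limit because the drift is Lipschitz. Densities relative to $\mu$ evolve by $P_t^*$.

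**Definition 2.2.** *Condition P* holds with $\rho\in(0,1]$ if $\rho\operatorname{Var}_\mu f\le\int|\nabla f|_2^2\,d\mu$ for all $f\in\mathcal C$.

This is the usual Poincaré hypothesis of hypocoercivity, and it does not involve $\chi$. If $G''\ge\rho-1$, then $\Omega^2+V+G''\ge\rho\,\Omega^2$. Condition P then holds for every $L$ and $V$, by the Bakry–Émery criterion [BGL] applied to the Galerkin approximations. This covers $\lambda u^4$ for all $\lambda>0$, and $\lambda\cos u$ for $|\lambda|<1$.

### 2.3. The regularization estimate

**Theorem 2.3.** *Let Condition A hold. There is a constant $C$, depending only on $\gamma$, such that for all $f\in\mathcal C$, $X\in\mathcal X$ and $t>0$,*
$$|\nabla P_tf(X)|_2^2\le\big(B+L+|X|+t^{-1}\big)^C\,\big(P_tf^2-(P_tf)^2\big)(X).\tag{2.3}$$

For linear drift, a regularization rate that is a power of $t$ corresponds to a finite hypocoercivity index [ASS]. Here the power is finite and independent of $L$. By contrast, the cost of fast controls for the free plate grows like $e^{c/t}$ [Mi].

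## 3. Applications of Theorem 2.3

We consider two classes of potentials.

- *Polynomial type:* $G$ is a polynomial of even degree $m\ge4$ with positive leading coefficient.
- *Periodic type:* $G$ is periodic, real-analytic and non-constant. In this case $m-3$ denotes the largest order of a zero of $G'''$.

The second class satisfies items (2) and (3) of Condition A with $\gamma=1/(m-3)$. For the first class, the flow is constructed for $\mu$-almost every initial state in the proof of Lemma 7.1, and it preserves $\mu$.

We assume item (1) of Condition A with a bound $b$ in place of $B$. In the statements below, $C$ depends only on $m$, and $c_1$ only on $G$ and $b$.

### 3.1. Long time behavior

**Theorem 3.1.** *Let $G$ be of polynomial or periodic type, and let Condition P hold. For every bounded measurable $f$ and every $\delta\in(0,\frac12)$,*
$$\operatorname{Var}_\mu(P_tf)\le\delta\|f\|_\infty^2\qquad\text{for}\quad t\ge\frac{c_1}\rho\Big(L+\log\frac1{\rho\delta}\Big)^C.$$

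**Corollary 3.2.** *Under the same assumptions, let $\nu$ be an initial law with relative entropy at most $D$ with respect to $\mu$, and let $\varepsilon\in(0,\frac12)$. Then*
$$\|\nu P_t-\mu\|_{TV}\le\varepsilon\qquad\text{for}\quad t\ge\frac{c_1}\rho\Big(L+\frac{D+1}\varepsilon+\log\frac1\rho\Big)^C.$$

*Proof.* Let $g=d\nu/d\mu$, $M>1$ and $|f|\le1$. We have $\nu(g>M)\le(D+1)/\log M$ and $\int_{g\le M}g^2d\mu\le M$. Therefore
$$|\nu P_tf-\mu f|\le\big(M\operatorname{Var}_\mu P_tf\big)^{1/2}+2(D+1)/\log M .$$
Take $\log M=4(D+1)/\varepsilon$ and $\delta=\varepsilon^2/(4M)$. ∎

In particular, the $\phi^4$ plate thermalizes in polynomial time from every initial law whose relative entropy is extensive. For periodic potentials we also bound the propagator norm on the space $L^2_0(\mu)$ of centered functions.

**Theorem 3.3.** *Let $G$ be of periodic type, let $V=0$, and let Condition P hold. Then*
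$$\|P_t\|_{\mathcal B(L^2_0(\mu))}\le2e^{-t/T_*}\quad\text{for all }t\ge0,\qquad T_*=c_1(L/\rho)^C.$$

### 3.2. Comparison with linear drift

**Proposition 3.4.** *Let $G=0$, and let $\chi\le b$ vanish at distance greater than $2$ from $\partial Q$. For large $L$ there are $V\ge0$, bounded in $C^1$ independently of $L$, and $f$ with $|f|\le1$, such that $\operatorname{Var}_\mu(P_tf)\ge c$ for all $t\le e^{cL}$. Here $c>0$ is independent of $L$.*

For this same $V$, adding $\lambda u^4$ with any fixed $\lambda>0$ makes the relaxation time polynomial. Thus a nonlinear FP-equation can be exponentially faster than the drift equation linearized at its equilibrium point.

**Remark 3.5.** We have not optimized the exponents. The proof uses the unbounded group velocity of the plate and the presence of a direction transverse to each wave vector. It does not settle the corresponding problem for lattice chains. In the setting of Theorem 3.1 we do not claim a spectral gap.

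## 4. Control of the linearized flow

In Sections 4–6 we assume Condition A. All times lie in $[0,1/B]$, except in the last step of Section 6.

### 4.1. Admissible controls

Put $q=V+G''(u)$, so that $|q|\le2B$. Let $J_{s,t}$ be the propagator of
$$\ddot w+\chi\dot w+\Omega^2w+qw=0 .$$
This equation differs from the free one by an operator of norm at most $CB$ on $\mathcal H^0$ and on $\mathcal H^2$. Hence, for every realization of the noise and $r\in\{0,2\}$,
$$|J_{s,t}y|_r\le C|y|_r,\qquad|J_{s,t}y-U(t-s)y|_r\le CB(t-s)|y|_r.\tag{4.1}$$
Since $|U(t)y-y|_0\le t|y|_2$, it follows that
$$|J_{s,t}(0,\psi)-(0,\psi)|_0\le CB(t-s)\|\psi\|_{L^2}.\tag{4.2}$$

Because $H^2\subset L^\infty$, the solution $X_t$ is continuously differentiable with respect to $\mathcal H^2$-perturbations of $X$, with derivative $J_{0,t}$. In particular $P_t\mathcal C\subset\mathcal C$. Its derivative under the shift $dW\mapsto dW+h\,dt$, with $h\in L^2([0,t]\times\mathbb T)$, is
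$$D_hX_t:=\int_0^tJ_{s,t}\big(0,\sqrt{2\chi}\,h(s)\big)ds .$$
We use this formula pathwise also for random $h$.

**Definition 4.1.** A random $h$ with $\mathbb E\|h\|<\infty$ is an *admissible control* on $[0,t]$ if there is a centered $I(h)\in L^2(\mathbb P)$ such that
$$\mathbb E\langle\nabla f(X_t),D_hX_t\rangle=\mathbb E[f(X_t)I(h)]\qquad\text{for all }f\in\mathcal C .$$
Both $h$ and $I(h)$ are required to be $\mathcal F_t$-measurable, where $(\mathcal F_t)$ is the filtration of $W$. The *cost* of $h$ is $[h]:=\|I(h)\|_2+\|\,\|h\|\,\|_4$.

Write $\xi(g)=\iint g\,dW$. For deterministic $g,g'$, Gaussian integration by parts shows that $g$ and $\xi(g)g'$ are admissible, with
$$I(g)=\xi(g),\qquad I(\xi(g)g')=\xi(g)\xi(g')-(g,g')_{L^2}.$$
Admissible controls can be added. By the Markov property, a control on $[s,s']\subset[0,t]$ that is admissible conditionally on $\mathcal F_s$ is admissible on $[0,t]$, subject to the stated integrability. To see this, apply the definition to $P_{t-s'}f$.

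By (4.1), $\|D_hX_t\|_{4,2}\le C[h]$. For $y\in\mathcal H^2$ we call $Y_t=J_{0,t}y+D_hX_t$ the *controlled variation*. It satisfies
$$\langle\nabla P_tf(X),y\rangle=\mathbb E\langle\nabla f(X_t),Y_t\rangle-\mathbb E[f(X_t)I(h)].\tag{4.3}$$
Our aim is to drive $Y_t$ to zero at polynomial cost.

### 4.2. The high modes

**Lemma 4.2.** *Let $K\ge1$ and $y\in\mathcal H^2$. There is a deterministic control $h$, linear in $y$, such that $\|h\|\le\Lambda t^{-1/2}|y|_2$ and*
$$|Y_t-U(t)\Pi_Ky|_r\le\Lambda\big(t+(Kt)^{-1}\big)|y|_r,\qquad r\in\{0,2\}.$$

*Proof.* In the variable $\phi=\Omega w+i\dot w$, the free equation with force $F$ reads $\dot\phi=-i\Omega\phi+iF$, and $|(w,\dot w)|_r=\|\phi\|_{H^{r-2}}$. Split $(1-\Pi_K)\phi(0)=\psi_1+\psi_2$, where $\psi_j$ has Fourier support in $|k_j|\ge K/2$.

Let $\beta(x)=\sum_l\beta_le^{ilx}$ be a smooth $L$-periodic real function supported within distance one of $L/2$, with $\beta_0=1$ and $\sum_l|\beta_l|(1+|l|)^3\le\Lambda$. Take
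$$F(s)=-\frac2t\sum_{j=1}^2\beta(x_j)\operatorname{Im}\big(e^{-is\Omega}\psi_j\big),\qquad h=F/\sqrt{2\chi}.$$
The force is supported in $\Sigma$, and $\|F(s)\|_{H^{r-2}}\le\Lambda|y|_r/t$. The free solution satisfies
$$e^{it\Omega}\phi(t)=\phi(0)-\sum_j\frac1t\int_0^te^{is\Omega}\beta(x_j)\big(e^{-is\Omega}\psi_j-e^{is\Omega}\bar\psi_j\big)ds.$$

Expand $\beta$. The term $l=0$ acting on $\psi_j$ gives $\psi_j$. Every other term is $\beta_l$ times a frequency shift by $le_j$, composed with a multiplier bounded by $\min(1,2/(t|\sigma|))$, where $\sigma$ is the phase mismatch.

- For $\psi_j$, we have $\sigma=l(2k_j+l)$. If $0<|l|\le|k_j|$, then $|\sigma|\ge\pi K/L$. If $|l|>|k_j|$, then $1\le2|l|/K$.
- For $\bar\psi_j$, we have $\sigma=\omega_{k+le_j}+\omega_k\ge K$.

The shift has norm at most $C(1+l^2)$ on $H^{r-2}$. So these terms add up to at most $\Lambda(Kt)^{-1}|y|_r$. Finally, by (4.1), replacing $U$ with $J$ causes an error of at most $\Lambda t|y|_r$. ∎

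## 5. Wave packets and interior forces

### 5.1. Wave packets

Let $w$ be a deterministic function with zero Cauchy data at $t=0$, such that $F=\ddot w+\Omega^2w$ is supported in $\Sigma$. Put
$$h[w]:=(2\chi)^{-1/2}F+(\chi/2)^{1/2}\dot w .$$
Then $\ddot w+\chi\dot w+\Omega^2w=\sqrt{2\chi}\,h[w]$. Itô's isometry and Duhamel's formula give
$$\mathbb E\big[z(t)\,\xi(h[w])\big]=w(t),\tag{5.1}$$
$$D_{h[w]}X_t=(w,\dot w)(t)-\int_0^tJ_{s,t}\big(0,q(s)w(s)\big)ds.\tag{5.2}$$
These identities extend to complex $w$ by linearity. Identity (5.2) extends pathwise to linear combinations with random coefficients.

Fix $\zeta\in C_c^\infty(\operatorname{int}Q)$ with $0\le\zeta\le1$, equal to one on $Q\setminus\Sigma$, and with derivatives bounded independently of $L$. For $k\in\mathbb L$ and $a\in C_c^\infty(\mathbb R^2\setminus Q)$, set
$$\Psi_k[a](t,x)=e^{i(k\cdot x-\omega_kt)}a_t(x-2kt),\qquad a_t:=e^{it\Delta}a.$$
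This function solves $i\partial_t\Psi=\Omega\Psi$ on $\mathbb R^2$, and hence the free plate equation. So $w=\zeta\Psi_k[a]$, regarded as a function on $\mathbb T$, is of the above kind, with $F=[\Omega^2,\zeta]\Psi_k[a]$.

The next two lemmas are proved in the Appendix.

**Lemma 5.1.** *Let $\mathcal K\subset\{k\in\mathbb L:|k|\ge K/2\}$, let $\|b_k\|_{C^4(\mathbb T)}\le M$ for $k\in\mathcal K$, and let $0\le\sigma\le1$. Then*
$$\sum_{k\in\mathcal K}\Big|\int g\,b_ke^{ik\cdot x}dx\Big|^2\le\Lambda M^2K^{-2\sigma}\|g\|_{H^\sigma}^2 .$$
*By duality, $\|\sum_kc_kb_ke^{ik\cdot x}\|_{L^2}^2\le\Lambda M^2\sum_k|c_k|^2$.*

**Lemma 5.2.** *Let $\bar u$ solve (1.2) with $W=0$ and initial state $X=(u_0,v_0)$, and write $u=\bar u+z+\tilde u$. For $p<\infty$,*
$$\|\,\|z(t)\|_{L^4}\|_p\le\Lambda t,\qquad\|\,\|\tilde u(t)\|_{L^2}\|_p\le\Lambda t^2,$$
$$\|\bar u(t)\|_{H^{3/4}}\le\Lambda(|X|),\qquad\|\bar u(t)-u_0\|_{L^2}\le\Lambda(|X|)\,t^{3/8}.$$

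### 5.2. The force exerted by two correlated waves

The following proposition is the central step.

**Proposition 5.3.** *Let $\eta=\Pi_{K_1}\eta$ be real and let $\tau\le1/B$. There is an admissible control $h$ on $[0,\tau]$, linear in $\eta$ and independent of $X=(u_0,v_0)$, with $[h]\le\Lambda(K_1,1/\tau)\|\eta\|_{L^2}$ and*
$$\big\|D_hX_\tau+\big(0,\zeta^2G'''(u_0)\eta\big)\big\|_{4,0}\le\Lambda(K_1,|X|)\,\tau^{1/12}\|\eta\|_{L^2}.$$

*Proof.* By linearity it suffices to treat $\eta=\cos(\kappa\cdot x+\vartheta)$ with $|\kappa|\le K_1$. In this proof $\Lambda_1$ stands for $\Lambda(K_1,|X|)$. Bounds on the control itself do not involve $|X|$.

*Step 1: the control.* Choose a unit vector $\theta\perp\kappa$ and set
$$K=5L/\tau,\qquad\mathcal K=\{k\in\mathbb L:|k/K-\theta|\le\tfrac12K^{-1/12}\},\qquad n=\#\mathcal K\ge cK^{11/6}.$$
Let $a(x)=a^\parallel(x\cdot\theta)\,a^\perp(x\cdot\theta^\perp)$ be real, where

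- $a^\parallel$ is supported in $[-3L,-2L]$ and $\int(a^\parallel)^2=2$;
- $a^\perp$ equals one on $[-L,L]$ and is supported in $[-2L,2L]$.

Put $a'=a\cos(\kappa\cdot x+\vartheta)$. We choose the profiles so that each fixed Sobolev norm of $a$ and $a'$, and hence of $a_t$ and $a'_t$, is at most $\Lambda(K_1)$. For $k\in\mathcal K$ define
$$w_k=\zeta\Psi_k[a],\quad w_k'=\zeta\Psi_k[a'],\quad h_k=h[w_k],\quad h_k'=h[w_k'],\quad\xi_k=\xi(h_k).$$
The control and the associated wave are
$$h=\frac Kn\sum_{k\in\mathcal K}\operatorname{Re}(\bar\xi_kh_k'),\qquad w=\frac Kn\sum_{k\in\mathcal K}\operatorname{Re}(\bar\xi_kw_k').$$
The control is a finite sum of terms $\xi(g)g'$. It is therefore admissible, with $[h]\le\Lambda(K_1,1/\tau)$. Identity (5.2) holds for $h$ and $w$.

The packets have left $Q$ by time $\tau$. Indeed, $(x-2k\tau)\cdot\theta\le-4L$ for $x\in Q$, so $Q-2k\tau$ misses the support of $a'$. Taylor's formula for $e^{i\tau\Delta}$ gives $\|a'_\tau\|_{H^2(Q-2k\tau)}\le\Lambda_1\tau^6$. Since $\|h_k\|\le\Lambda K^{5/2}$, we obtain
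$$\|(w,\dot w)(\tau)\|_{4,0}\le\Lambda_1K\cdot K^{5/2}\cdot K^2\tau^6\le\Lambda_1K^{-1/2}.\tag{5.3}$$

*Step 2: size of $w$.* At each time, $[\Omega^2,\zeta]\Psi_k[a]$ and $\zeta\partial_t\Psi_k[a]$ have the form $b_ke^{ik\cdot x}$ with $\|b_k\|_{C^4}\le\Lambda K^3$. Apply Lemma 5.1 and integrate over $[0,\tau]$:
$$\mathbb E\Big|\sum_kc_k\xi_k\Big|^2=\Big\|\sum_kc_kh_k\Big\|^2\le\Lambda K^5\sum_k|c_k|^2.\tag{5.4}$$
Using (5.4) at each point $x$ gives
$$\mathbb E\|w(t)\|_{L^2}^2\le\Lambda_1K^7/n\le\Lambda_1K^{31/6}.\tag{5.5}$$

For deterministic $g$, combine (5.4) with Lemma 5.1 applied to $w_k'(t)$. As $K^7/n^2\le CK^{10/3}$, this gives
$$\mathbb E\Big|\int g\,w(t)\,dx\Big|^2\le\Lambda_1K^{10/3-2\sigma}\|g\|_{H^\sigma}^2 .$$
Replace $g$ by $ge^{il\cdot x}$, multiply by $\omega_l^{-2}$, and sum over $l\in\mathbb L$. Since $\sum_l\omega_l^{\sigma-2}\le\Lambda$ for $\sigma\le3/4$, we find
$$\mathbb E\|g\,w(t)\|_{H^{-2}}^2\le\Lambda_1K^{10/3-2\sigma}\|g\|_{H^\sigma}^2,\qquad\sigma\in\{0,\tfrac34\}.\tag{5.6}$$

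*Step 3: the source $qw$ is almost deterministic.* By Taylor's formula,
$$q=V+G''(\bar u)+G'''(\bar u)z+\mathcal R,\qquad|\mathcal R|\le B(z^2+|\tilde u|).$$
With $M(t,x):=\mathbb E[z\,w]$ we decompose
$$qw-G'''(\bar u)M=\big(V+G''(\bar u)\big)w+G'''(\bar u)(zw-M)+\mathcal Rw .$$
We bound the three terms in $L^4(\mathbb P;H^{-2})$, at each $t\le\tau$. We use that all moments of a Hilbert-space-valued Gaussian polynomial of degree at most two are equivalent [Bog].

Lipschitz maps act on $H^{3/4}$, so $\|V+G''(\bar u)\|_{H^{3/4}}\le\Lambda_1$. By (5.6) with $\sigma=3/4$, the first term is at most $\Lambda_1K^{11/12}$.

For the second term, let $\alpha_i=\xi(g_i)$ and $\beta_i=\xi(g_i')$ be finitely many real Gaussian variables, and put $T=\sum g_i\otimes g_i'$. Wick's formula gives
$$\operatorname{Var}\sum\alpha_i\beta_i=\|T\|_{HS}^2+\operatorname{tr}T^2\le2\,\mathbb E\Big(\sum\alpha_i\beta_i^\circ\Big)^2,$$
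where $(\beta_i^\circ)$ is an independent copy of $(\beta_i)$. Apply this to each real Fourier coefficient of $G'''(\bar u)zw$, with an independent copy $w^\circ$ of $w$. Then condition on $z$ and use (5.6) with $\sigma=0$:
$$\mathbb E\|G'''(\bar u)(zw-M)\|_{H^{-2}}^2\le2\,\mathbb E\|G'''(\bar u)z\,w^\circ\|_{H^{-2}}^2\le\Lambda_1K^{10/3}\,\mathbb E\|z\|_{L^2}^2 .$$
By Lemma 5.2 the second term is therefore at most $\Lambda_1K^{2/3}$.

For the third term, $\|\mathcal Rw\|_{H^{-2}}\le C\|\mathcal R\|_{L^2}\|w\|_{L^2}$. Lemma 5.2 and (5.5) give the bound $\Lambda_1K^{-2}K^{31/12}=\Lambda_1K^{7/12}$.

Integrating over a time interval of length $5L/K$ and using the pathwise bound (4.1), we conclude that
$$\Big\|\int_0^\tau J_{t,\tau}\big(0,qw-G'''(\bar u)M\big)dt\Big\|_{4,0}\le\Lambda_1K^{-1/12}.\tag{5.7}$$

*Step 4: the mean force.* By (5.1), the oscillating phases cancel in $M$:
$$M(t,x)=\frac Kn\sum_k\operatorname{Re}(\bar w_kw_k')=\zeta(x)^2\,\frac Kn\sum_k\operatorname{Re}(\bar a_ta_t')(x-2kt).$$
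In particular $|M|\le\Lambda_1K$. By (4.2) and Lemma 5.2, we may replace $J_{t,\tau}$ by the identity and $\bar u$ by $u_0$ in $\int_0^\tau J_{t,\tau}(0,G'''(\bar u)M)dt$. The error in $\mathcal H^0$ is at most $\Lambda_1\tau^{3/8}$.

It remains to integrate $M$. Substitute $s=Kt$, replace $a_t,a'_t$ by $a,a'$, and replace $k/K$ by $\theta$. These changes cause a uniform error of at most $\Lambda_1K^{-1/12}$. For $x\in Q$, the condition $\kappa\perp\theta$ gives
$$\int_0^{5L}(aa')(x-2s\theta)\,ds=\cos(\kappa\cdot x+\vartheta)\int_0^{5L}a^\parallel(x\cdot\theta-2s)^2ds=\eta(x).$$
Hence $\|\int_0^\tau M\,dt-\zeta^2\eta\|_\infty\le\Lambda_1K^{-1/12}$. Together with (5.2), (5.3) and (5.7), this proves the proposition. ∎

### 5.3. Arbitrary forces

The force in Proposition 5.3 vanishes where $G'''(u)$ does. The noise makes this set small, uniformly in the initial state.

**Lemma 5.4.** *For all $X$ and $\delta>0$,*
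$$\mathbb E\operatorname{meas}\{x:|G'''(u(t,x))|\le\delta\}\le\Lambda(1/t)\,\delta^\gamma.$$

*Proof.* Take $k=Ke_1\in\mathbb L$ and $\tau=L/K\le t$. Choose $a\in C_c^\infty(\mathbb R^2\setminus Q)$ equal to one on $Q-2Le_1$, with each fixed Sobolev norm at most $\Lambda$. For $0\le s\le\tau$ put
$$w=\zeta\Psi_k[a]+(1-\zeta)(s/\tau)^2e^{i(k\cdot x-\omega_ks)}.$$
Then $\|w\|_\infty\le\Lambda$, and $w(\tau,x)=e^{i(k\cdot x-\omega_k\tau)}+O(\Lambda\tau)$ uniformly in $x$.

Apply $h[w]$ during $[t-\tau,t]$. The integral in (5.2) is $O(\Lambda\tau)$ in $\mathcal H^2$, so its first component is $O(\Lambda\tau)$ in $L^\infty$. For a suitable $K\le\Lambda(1/t)$ we thus have
$$|D_{h[w]}u(t,x)-e^{i(k\cdot x-\omega_k\tau)}|\le\tfrac15$$
for all $x$ and every realization of the noise. Consequently $\mathbb T$ splits into two deterministic sets, on each of which $\frac12\le|D_hu(t,x)|\le2$, with $h=\operatorname{Re}h[w]$ and $h=\operatorname{Im}h[w]$ respectively. Moreover $\|h\|\le\Lambda(1/t)$.

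Write $dW=dW^\perp+\lambda h\,dt$, where $\lambda$ is Gaussian with variance $\|h\|^{-2}$ and independent of $W^\perp$. Fix $W^\perp$. The increments of $u(t)$ in $\lambda$ belong to $H^2\subset C(\mathbb T)$. For $x$ in the set corresponding to $h$, the map $\lambda\mapsto u(t,x)$ is monotone, with slope between $\frac12$ and $2$ in absolute value.

By item (3) of Condition A, the values of $\lambda$ with $|G'''(u(t,x))|\le\delta$ have measure at most $2B\delta^\gamma$ in any interval of length $\frac12$. Over a partition of $\mathbb R$ into such intervals, the suprema of the density of $\lambda$ sum to at most $C(1+\|h\|)$. Fubini's theorem finishes the proof. ∎

We can now imitate an instantaneous impulse applied anywhere in the plate.

**Proposition 5.5.** *Let $0<s<t$ and $\varepsilon\le1$, and let $\psi=\Pi_{K_0}\psi$ be real. There is an admissible control $h$ on $[0,t]$, linear in $\psi$, with*
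$$\|D_hX_t-J_{s,t}(0,\psi)\|_{4,0}\le\varepsilon\|\psi\|_{L^2},\qquad[h]\le\Lambda\Big(K_0,|X|,\frac1s,\frac1{t-s},\frac1\varepsilon\Big)\|\psi\|_{L^2}.$$

*Proof.* Normalize $\|\psi\|_{L^2}=1$, so that $\|\psi\|_{C^1}\le\Lambda(K_0)$. Put
$$g=G'''(u(s)),\qquad\eta_0=\frac{g\,\psi}{g^2+\delta^4},\qquad\eta=\Pi_{K_1}\eta_0 .$$
We have $|\psi-g\eta_0|\le|\psi|$ everywhere, and $|\psi-g\eta_0|\le\delta^2|\psi|$ where $|g|>\delta$. For $\delta\le1$, Lemma 5.4 gives
$$\|\,\|\psi-g\eta_0\|_{L^2}\|_4\le\Lambda(K_0,1/s)\,\delta^{\gamma/4}.$$
Next, $\|\eta_0\|_{H^{3/4}}\le\Lambda(K_0,1/\delta,|X_s|)$. By (2.2),
$$\|\,\|g(\eta_0-\eta)\|_{L^2}\|_4\le\Lambda(K_0,1/\delta,|X|)\,K_1^{-3/4}.$$
Also $\|\eta\|_{L^2}\le\delta^{-2}$ surely.

On $[s,s+\tau]$, with $\tau\le t-s$, apply Proposition 5.3 to $-\eta$, conditionally on $\mathcal F_s$. Add the deterministic control $(1-\zeta^2)\psi/(\tau\sqrt{2\chi})$, which is supported in $\Sigma$. By (4.2) and (2.2), the response at time $s+\tau$ equals
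$$\big(0,\zeta^2g\eta+(1-\zeta^2)\psi\big)$$
up to an error $\Lambda(K_1,1/\delta,|X|)\tau^{1/12}$ in $\|\cdot\|_{4,0}$. Moreover, $(0,\psi)$ differs from $J_{s,s+\tau}(0,\psi)$ by at most $CB\tau$.

Choose $1/\delta$, then $K_1$, then $1/\tau$, each a sufficiently large fixed power of the preceding parameters. All errors are then at most $c\varepsilon$. Apply $J_{s+\tau,t}$ and use (4.1). ∎

## 6. Proof of the main result

The interior forces are accurate in $\mathcal H^0$, but their errors are polynomially large in $\mathcal H^2$. We therefore keep track of both norms.

**Proposition 6.1.** *Let $y\in\mathcal H^2$ and $\varepsilon\le1$, and put $\Lambda_*=\Lambda(|X|,1/t,1/\varepsilon)$. There is an admissible control on $[0,t]$ such that*
$$\|Y_t\|_{4,0}\le\varepsilon|y|_0,\qquad\|Y_t\|_{4,2}\le\varepsilon|y|_2+\Lambda_*|y|_0,\qquad[h]\le\Lambda_*|y|_2.$$

*Proof.* It suffices to prove this with $C\varepsilon$ in place of $\varepsilon$. Choose $t_1=\varepsilon t/\Lambda\le t/3$ and then $K_0=\Lambda/(\varepsilon t_1)$. Lemma 4.2 on $[0,t_1]$ gives
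$$Y_{t_1}=y_1+e,\qquad y_1=U(t_1)\Pi_{K_0}y=:(p_0,p_1),\qquad|e|_r\le2\varepsilon|y|_r\quad(r=0,2).$$
The vector $y_1$ is deterministic, and $|y_1|_2\le\Lambda(K_0)|y|_0$.

Let $\ell\le t/3$ and $t_2=t_1+\ell$. Apply Duhamel's formula on $[t_1,t_2]$ to $w(s)=(t_2-s)p_0/\ell$. This yields the identity
$$\begin{aligned}J_{t_1,t}y_1={}&J_{t_1,t}(0,p_1+p_0/\ell)-J_{t_2,t}(0,p_0/\ell)\\&+\int_{t_1}^{t_2}J_{s,t}(0,\chi p_0/\ell)\,ds-\int_{t_1}^{t_2}J_{s,t}\big(0,(\Omega^2+q)w\big)\,ds .\end{aligned}$$
The last term is at most $\Lambda(K_0)\,\ell\,|y|_0$ in $\mathcal H^0$. We fix $\ell$ so that this is at most $\varepsilon|y|_0$. The third term is the exact response to the deterministic control $\sqrt{\chi/2}\,p_0/\ell$. The first two terms are reproduced by Proposition 5.5, used with accuracy $\varepsilon/\Lambda(K_0,1/\ell)$.

Let $h'$ be minus the sum of these three controls. Then
$$[h']\le\Lambda_*|y|_0,\qquad\|J_{t_1,t}y_1+D_{h'}X_t\|_{4,0}\le3\varepsilon|y|_0 .$$
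The $\|\cdot\|_{4,2}$-norm of the same vector is at most $C(|y_1|_2+[h'])\le\Lambda_*|y|_0$. Adding $J_{t_1,t}e$ and using (4.1) completes the proof. ∎

All numerical parameters above can be chosen to depend on $X$ only through $\lceil|X|\rceil$. The control is then linear in $y$ and jointly measurable in $(X,y,W)$. We may therefore apply the proposition conditionally on the past.

*Proof of Theorem 2.3.* First let $t\le1/B$. Let $C_1$ be the exponent in $\Lambda_*$, and fix $\varepsilon=4^{-C_1-1}$. Put $T_n=(1-2^{-n})t$ and $Y^{(0)}=y$. On $[T_{n-1},T_n]$ apply Proposition 6.1 to $(X_{T_{n-1}},Y^{(n-1)})$, conditionally on $\mathcal F_{T_{n-1}}$. Call the resulting control $h^{(n)}$ and the new variation $Y^{(n)}$.

The constant $\Lambda_n$ of the $n$-th step is random. By (2.2) it satisfies
$$\|\Lambda_n\|_{12}\le2^{C_1n}\Lambda(|X|,1/t).$$
The first estimate of Proposition 6.1 gives $\|Y^{(n)}\|_{4,0}\le\varepsilon^n|y|_0$. The second estimate and Hölder's inequality give
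$$\|Y^{(n)}\|_{3,2}\le\varepsilon\|Y^{(n-1)}\|_{3,2}+\|\Lambda_n\|_{12}\,\varepsilon^{n-1}|y|_0 .$$
Hence
$$\|Y^{(n)}\|_{3,2}\le\Lambda(|X|,1/t)\,(n+1)(2^{C_1}\varepsilon)^n|y|_2\longrightarrow0 .$$
The third estimate gives
$$\|I(h^{(n)})\|_2\le\|\Lambda_n\|_6\|Y^{(n-1)}\|_{3,2}\le\Lambda(|X|,1/t)\,n\,4^{-n}|y|_2 .$$
So $I=\sum_nI(h^{(n)})$ converges in $L^2$. It is centered, and $\|I\|_2\le\Lambda(|X|,1/t)|y|_2$.

Apply (4.3) to $h^{(1)}+\dots+h^{(n)}$, for which $Y_t=J_{T_n,t}Y^{(n)}$, and let $n\to\infty$. Since $\nabla f$ is bounded,
$$\langle\nabla P_tf(X),y\rangle=-\mathbb E\big[(f(X_t)-P_tf(X))\,I\big].$$
The Cauchy–Schwarz inequality proves (2.3) for $t\le1/B$.

For $t>1/B$, apply this case at time $1/B$ to $P_{t-1/B}f$, and use $(P_sf)^2\le P_sf^2$. ∎

## 7. Proof of the decay estimates

In this section $B$ is enlarged to dominate all constants depending on $G$ and $b$. Exponents depend only on $m$. Norms and variances of functions on $\mathcal X$ refer to $L^2(\mu)$.

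### 7.1. Polynomial and periodic potentials

**Lemma 7.1.** *Let $G$ be of polynomial or periodic type. There is $c>0$ such that the following holds for $R\ge\Lambda$. There are a potential $G_R$, satisfying Condition A with constants $R^C$ and $\gamma=1/(m-3)$, and a function $0\le\pi_R\le1$, such that the semigroup $P_t^R$ of $G_R$ obeys*
$$|P_1f-P_1^Rf|\le2\pi_R\|f\|_\infty\quad\mu\text{-a.e.},\qquad\int\pi_R\,d\mu\le e^{-R^c}.$$
*Moreover, $d\mu/d\mu_0\le e^{BL^2}$.*

The proof is in the Appendix.

*Proof of Theorem 3.1.* Let $f\in\mathcal C$ with $|f|\le1$. Put $\Gamma=P_1f^2-(P_1f)^2$, and define $\Gamma_R$ in the same way from $P_1^R$. Then $|\Gamma-\Gamma_R|\le6\pi_R$, and
$$\int\Gamma\,d\mu=\operatorname{Var}f-\operatorname{Var}P_1f=:\mathcal E(f).$$
Condition P and Theorem 2.3, applied to $G_R$, give
$$\rho\operatorname{Var}P_1^Rf\le\int(R+|X|)^C\,\Gamma_R\,d\mu .$$
Gaussian concentration gives $\mu_0(|X|>r)\le e^{-r^2/8}$ for $r\ge CL$. By the density bound, the region $|X|>R$ therefore contributes at most $e^{-R}$ when $R\ge\Lambda$. The remaining region contributes at most $R^C(\mathcal E(f)+6e^{-R^c})$.

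Also $\operatorname{Var}P_1f\le2\operatorname{Var}P_1^Rf+8e^{-R^c}$. After adjusting the constants, we arrive at
$$\operatorname{Var}f\le A\,\mathcal E(f)+\epsilon_R,\qquad A=\rho^{-1}R^C,\quad\epsilon_R=\rho^{-1}e^{-R^c}.$$
This is a weak Poincaré inequality in the sense of [RW]. By density it holds for all measurable $f$ with $|f|\le1$.

The numbers $v_n=\operatorname{Var}P_nf$ thus satisfy $v_{n+1}-\epsilon_R\le(1-1/A)(v_n-\epsilon_R)$. Hence $v_n\le e^{-n/A}+\epsilon_R$. Choose $R=\Lambda(\log\frac1{\rho\delta})$ so that $\epsilon_R\le\delta/2$, and take $n\ge A\log(2/\delta)$. The variance is non-increasing in $t$, so the theorem follows. ∎

### 7.2. The propagator norm

**Lemma 7.2.** *For $t\ge0$, $\|S(t)\|_{\mathcal B(\mathcal X)}\le\Lambda e^{-t/\Lambda}$.*

This linear estimate is also proved in the Appendix.

*Proof of Theorem 3.3.* Choose $T\in[1,\Lambda]$ with $\|S(T)\|_{\mathcal B(\mathcal X)}\le\frac14$. Since $V=0$ and $G'$ is bounded, (2.1) and Lemma 7.2 give $|X_T|\le\frac14|X_0|+|Z_T|+\Lambda$, where $\mathbb E|Z_T|^2\le\Lambda$. Consider the events
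$$E_1=\{|X_T|\ge\tfrac12\max(|X_0|,R)\},\qquad E_2=\{|X_0|\ge\tfrac12\max(|X_T|,R)\}.$$
For $R\ge\Lambda$, Chebyshev's inequality gives $\mathbb P(E_1\mid X_0)\le\frac1{64}$. For the stationary process, time reversal then gives $\mathbb P(E_2\mid X_T)\le\frac1{64}$.

The event $\{|X_0|>R\}$ is contained in $E_1\cup E_2$. Applying the Cauchy–Schwarz inequality on each of the two events yields
$$\big|\mathbb E\big[\varphi(X_0)f(X_T)1_{|X_0|>R}\big]\big|\le\tfrac14\|\varphi\|\,\|f\|$$
for all $\varphi,f\in L^2(\mu)$. This means that $\|1_{|X|>R}\,P_Tf\|\le\frac14\|f\|$.

Let $f\in\mathcal C$ be centered with $\|f\|=1$, and put $g=P_Tf$. Let $\phi\in\mathcal C$ take values in $[0,1]$, equal one for $|X|\le R$, vanish for $|X|\ge2R$, and satisfy $|\nabla\phi|_2\le2/R$. Condition P and Theorem 2.3 give
$$\|g\|\le(\operatorname{Var}\phi g)^{1/2}+\tfrac14\le\rho^{-1/2}\Big(\Lambda(R)\big(1-\|g\|^2\big)^{1/2}+\frac2R\Big)+\frac14 .$$
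Take $R=\Lambda+8\rho^{-1/2}$. Then either $\|g\|\le\frac34$, or $1-\|g\|^2\ge1/\Lambda(1/\rho)$. By density,
$$\|P_T\|_{\mathcal B(L_0^2(\mu))}\le1-1/\Lambda(1/\rho).$$
The semigroup property and contractivity give the theorem. ∎

## Appendix A. Deferred proofs

*Proof of Lemma 5.1.* Expand $b_k=\sum_{l\in\mathbb L}\beta_l(k)e^{il\cdot x}$, where $|\beta_l(k)|\le CM(1+|l|)^{-4}$. For $k\in\mathcal K$ we have $K^\sigma\le C(1+|l|)\,\omega_{k+l}^{\sigma/2}$. By Minkowski's inequality and Parseval's identity, the square root of the left-hand side is at most
$$CLMK^{-\sigma}\|g\|_{H^\sigma}\sum_l(1+|l|)^{-3}.$$
The last sum is at most $\Lambda$. ∎

*Proof of Lemma 5.2.* Define $Z^0=(z^0,\dot z^0)$ like $Z$, with $U$ in place of $S$. At every $x$,
$$\mathbb Ez^0(t,x)^2\le2B\int_0^tL^{-2}\sum_k\frac{\sin^2(\omega_ks)}{\omega_k^2}\,ds\le CBt^2 .$$
Gaussian moment bounds give the first estimate for $z^0$. Moreover $|Z_t-Z^0_t|\le CB\int_0^t|Z_s|\,ds$, and $H^{3/4}\subset L^4$. This proves the estimate for $z$.

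By (2.1), $\|\tilde u(t)\|_{L^2}\le CB\int_0^t\|z+\tilde u\|_{L^2}\,ds$, and Gronwall's lemma gives the second estimate. The third is (2.2) without noise. The fourth follows from Duhamel's formula and $|U(t)X-X|_0\le2t^{3/8}|X|$. ∎

*Proof of Lemma 7.1.* The density bound follows from $G\ge\inf G$, $V\ge0$, and Jensen's inequality for the normalizing constant. For periodic $G$, take $G_R=G$ and $\pi_R=0$. For polynomial $G$ we use a quantitative form of Bourgain's invariant measure argument [Bo].

Define $G_R\in C^3$ by $G_R=G$ on $[-R,R]$ and
$$G_R'''(s)=G'''(\pm R)\cos(s\mp R)\qquad\text{for }\pm s\ge R .$$
For large $R$ we have $G''(\pm R)\ge|G'''(\pm R)|\ge1$ and $\pm G'(\pm R)>0$. Thus $G_R$ satisfies Condition A as claimed. Uniformly in $R$, it also satisfies $G_R\ge\inf G$ and $|G_R|+|G_R'|\le B(1+|s|)^m$. Its Gibbs measure $\mu_R$ therefore obeys the same density bound. For $p\ge BL^2$, this bound implies
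$$\|\cdot\|_{L^p(\mu_R)}\le e\,\|\cdot\|_{L^p(\mu_0)},$$
and likewise for $\mu$.

Let $u^{\rm lin}$ be the first component of $S(t)X_0+Z_t$. For $X_0\sim\mu_0$ it is a Gaussian field, stationary in time, of bounded variance. Put $e_x=(\Omega^{-2}\delta_x,0)$, which is bounded in $\mathcal H^{5/2}$. Then
$$\mathbb E|u^{\rm lin}(t,x)-u^{\rm lin}(0,x)|^2=2\langle e_x,e_x-S(t)e_x\rangle\le\Lambda t^{1/4},\qquad t\le1 .$$
The spatial increments have variance $|e_x-e_{x'}|_2^2\le C|x-x'|^{1/2}$. By Dudley's bound and Gaussian concentration [Bog], the supremum of $|u^{\rm lin}|$ over $[0,1]\times\mathbb T$ has $L^p$-norm at most $\Lambda\sqrt p$.

Now run the $G_R$-equation from $\mu_R$. Since $S(t)$ is a contraction on $\mathcal H^2$,
$$\sup_{t\le1}\|u-u^{\rm lin}\|_\infty\le C\int_0^1\|Vu+G_R'(u)\|_{L^2}\,dt .$$
Stationarity and the comparison of moments give $\|\sup_{t\le1}\|u\|_\infty\|_p\le\Lambda p^m$ for $p\ge BL^2$. Take $p=R^c$ with $c$ small. For $R\ge\Lambda$, the probability that $\|u\|_\infty$ reaches $R$ before time one is then at most $e^{-R^c}$.

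The same bound holds for $\mu(\|u\|_\infty\ge R)$. The measures $\mu$ and $\mu_R$ are proportional on $\{\|u\|_\infty<R\}$, so their total variation distance is at most $Ce^{-R^c}$.

Let $\pi_R(X)$ be the probability of reaching $R$ before time one when starting from $X$. After decreasing $c$, we have $\int\pi_R\,d\mu\le e^{-R^c}$. Until $\|u\|_\infty$ reaches $R$, the solutions for all $G_{R'}$ with $R'\ge R$ coincide and solve (1.2). This defines, for $\mu$-almost every initial state, a unique solution on $[0,1]$ with bounded $u$. Its law is the total variation limit of the stationary laws for $G_R$. Hence $\mu$ is invariant, and iteration gives a global Markov flow. The estimate for $P_1-P_1^R$ follows from the same coupling. ∎

*Proof of Lemma 7.2.* Ingham's inequality [In] states that
$$\int_0^T\Big|\sum_jc_je^{i\nu_jt}\Big|^2dt\ge cT\sum_j|c_j|^2$$
if the real numbers $\nu_j$ are $d$-separated and $T\ge4\pi/d$. The distinct numbers $\pm\omega_k$ are $(2\pi/L)^2$-separated, so we may take $T=L^2$.

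An eigenfunction of $\Omega$ is a sum over $k_2$ of terms
$$e^{ik_2x_2}\big(\alpha\cos k_1(x_1-\tfrac L2)+\beta\sin k_1(x_1-\tfrac L2)\big),$$
with $|k_1|$ determined by $k_2$. By orthogonality in $x_2$ and parity in $x_1$, the strip $|x_1-L/2|\le1$ carries a fraction at least $cL^{-3}$ of its squared norm. Thus the velocity $v^0$ of $U(t)y$ satisfies
$$\int_0^T\|\sqrt\chi\,v^0\|_{L^2}^2\,dt\ge cL^{-1}|y|_2^2 .$$

We compare this with the velocity $v$ of $S(t)y$, as in [Ha]. Duhamel's formula gives $\|v^0-v\|_{L^2}\le\int_0^T\|\chi v\|_{L^2}\,dt$. Therefore
$$\int_0^T\|\sqrt\chi\,v^0\|_{L^2}^2\,dt\le2(1+B^2T^2)\int_0^T\|\sqrt\chi\,v\|_{L^2}^2\,dt=(1+B^2T^2)\big(|y|_2^2-|S(T)y|_2^2\big).$$
This proves the decay on $\mathcal H^2$.

The generator of $S$ commutes with $S$ and is an isomorphism $\mathcal H^2\to\mathcal H^0$. Its inverse is $(u,v)\mapsto(-\Omega^{-2}(v+\chi u),u)$, and both maps have norm at most $CB$. So the decay holds on $\mathcal H^0$ as well, and on $\mathcal X$ by interpolation. ∎

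*Proof of Proposition 3.4.* Let $\varphi_0=\exp(-\sqrt{1+|x|^2})$. For a large absolute constant $\nu$, the function $V_0=\nu^2-\Omega^2\varphi_0/\varphi_0$ is non-negative and bounded in $C^1(\mathbb R^2)$. Put $V=\zeta V_0$ and $\varphi=\zeta\varphi_0$. The functions $(\Omega^2+V-\nu^2)\varphi$ and $\sqrt\chi\,\varphi$ are $O(e^{-cL})$ in $L^2$.

Let $\ell=\int(\nu u+iv)\varphi\,dx$. Under $\mu$, the covariances of $u$ and $v$ are at most the identity. Equation (1.2) therefore gives, for the stationary process,
$$\|e^{i\nu t}\ell(X_t)-\ell(X_0)\|_2\le C(1+t)e^{-cL}.$$
For $f=\min(|\ell|,1)$ it follows that $\|P_tf-f\|_{L^2(\mu)}\le C(1+t)e^{-cL}$.

The real and imaginary parts of $\ell$ are independent centered Gaussian variables of bounded variance. The variance of the imaginary part is bounded below. Hence $\operatorname{Var}_\mu f\ge c$, and the claim follows after decreasing $c$. ∎
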